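\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}

\begin{document}
\title{On the density of the contact set in the Alt-Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine in every dimension the exponents $\gamma$ for which minimizers of the Alt-Phillips functional have a contact set of positive density at all free boundary points. For $n\ge5$ the condition is $\gamma<2/(n-2)$. For the remaining $\gamma<1$ we give the optimal bound on the dimension of the set where the density vanishes, and we show that in high dimensions the blow-ups at such points need not be radial. The main tool is a Hardy inequality with constant $1/4$. It holds for all minimizers with $-2<\gamma\le 2/3$, including those of the Alt-Caffarelli functional, and it does not follow from stability.
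\end{abstract}

\maketitle

\section{Introduction}

Nonnegative minimizers of the Alt-Phillips functional
$$J(u,\Omega)=\int_\Omega \frac12|\nabla u|^2+u^\gamma\chi_{\{u>0\}}\,dx,\qquad -2<\gamma<2,$$
can vanish on a nontrivial set, the {\it contact set} $\{u=0\}$. The size of this set near the free boundary is one of the basic differences between the two classical members of the family.

In the one-phase problem, $\gamma=0$, Alt and Caffarelli \cite{AC} proved that the contact set has uniformly positive density at every free boundary point. In particular it has no cusps, no isolated points and no lower dimensional pieces. De Silva and Savin \cite{DS3} obtained density estimates for negative $\gamma$ as well.

In the obstacle problem, $\gamma=1$, the situation is the opposite. By Caffarelli's theory \cite{C}, the singular points are exactly those where the contact set has density zero, and the blow-ups there are quadratic polynomials. Points of zero density also occur for each $\gamma\in(1,2)$, already on the real line.

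The intermediate exponents $\gamma\in(0,1)$ were studied by Phillips \cite{P1,P2} and by Alt and Phillips \cite{AP}, who proved the regularity of the reduced free boundary. De Silva and Savin \cite{DS1} later placed the Euler-Lagrange equations for all $\gamma\in[0,2)$ in a single class of degenerate one-phase problems, with a common theory near flat points. These results leave open which of the two pictures above holds at the other points.

The question was raised by Savin and Yu \cite{SY1}. They showed that the radial homogeneous solution, whose contact set is one point, is a minimizer if $n\ge3$ and $\gamma$ is close to $1$. Carducci and Tortone \cite{CT} found the exact range in which this particular solution minimizes. In the other direction, Fern\'andez-Real \cite{FR} proved that no homogeneous solution which is positive away from the origin can be stable when the radial one is unstable. For $n\le5$ the ranges in \cite{CT} and \cite{FR} are complementary. For $n=6$ there is a gap between them. For $n\ge7$ the radial solution is stable for every $\gamma\in(0,1)$, see \cite{SY1}, so the second variation cannot give a density estimate for any of these exponents.

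In this paper we answer the question for all $n$ and $\gamma$. In place of the second variation we use a linear inequality which is obtained by averaging the minimality condition over perturbations of {\it all} amplitudes.

\subsection{Set-up and definitions.}
As in \cite{AP,DS1} we pass to a function $w$ with linear scaling,
$$u=\Big(\frac{\sqrt2}{\beta}\,w\Big)^\beta,\qquad \beta:=\frac2{2-\gamma},\qquad s:=\beta\gamma=2\beta-2.$$
The exponents $\gamma=-2,0,\frac23,1$ correspond to $s=-1,0,1,2$. The energy $J(u)$ is a positive multiple of
$$E(w):=\int_{\{w>0\}}w^s\,(|\nabla w|^2+1)\,dx .$$
We say that $u\ge0$, or equivalently $w$, is a minimizer in $\Omega$ if no nonnegative competitor which agrees with it outside a compact subset has less energy. Minimizers are continuous \cite{P1,AC,DS2}. In $\{w>0\}$ they are smooth and solve $\Delta u=\gamma u^{\gamma-1}$, that is
\be\label{eq}
\Delta w=\frac s2\,\frac{1-|\nabla w|^2}{w}.
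\ee
We write $F(w):=\p\{w>0\}\cap\Omega$ for the free boundary. Constants which depend only on $n$ and $\gamma$ are called universal.

\begin{defn}
A {\it cone} is a minimizer $w\not\equiv0$ in $\R^n$ which is homogeneous of degree one. A cone is {\it thin} if $\{w=0\}$ has empty interior, and {\it positive} if $\{w=0\}=\{0\}$.
\end{defn}

For $\gamma\in(0,1)$ the radial homogeneous solution of \eqref{eq} is
\be\label{rad}
w=c_n|x|,\qquad c_n^{-2}=1+\frac{2(n-1)}s,
\ee
and we define
\be\label{n0}
n_0(\gamma):=\begin{cases}
2+\dfrac2\gamma=3+\dfrac2s & \text{if } 0<\gamma\le\frac23,\\[2mm]
4-s+2\sqrt{2-s} & \text{if } \frac23\le\gamma<1.
\end{cases}
\ee
This function decreases from $+\infty$ to $2$, and $n_0(2/3)=5$.

\subsection{Main results.}
The first theorem locates the transition between the two types of behavior.

\begin{thm}[Density of the contact set]\label{T1}
Let $0<\gamma<1$ and $n<n_0(\gamma)$. If $w$ is a minimizer in $B_1\subset\R^n$ and $0\in F(w)$, then for each $r<1$
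$$\{w=0\}\cap B_r\quad\text{contains a ball of radius } cr,$$
with $c>0$ universal. If instead $n\ge n_0(\gamma)$, there is a minimizer whose contact set is a single point.
\end{thm}

Thus the Alt-Caffarelli density estimate holds precisely when
$$\gamma<\frac{18-8\sqrt2}7\quad(n=3),\qquad \gamma<2-\frac2{\sqrt3}\quad(n=4),\qquad \gamma<\frac2{n-2}\quad(n\ge5).$$
The last sentence of the theorem is due to Carducci and Tortone \cite{CT}. The estimate is new for $n\ge6$, except for the part $n=6$, $\gamma<3-\sqrt5-\frac{3-\sqrt5}{2}=\frac{3-\sqrt5}2$. That part and the case $n\le5$ also follow from \cite{FR} by dimension reduction.

The positive phase always contains balls of radius $cr$, see \cite{AP}. Hence for $n<n_0(\gamma)$ the relative isoperimetric inequality and the measure estimate of \cite{P2,DS1} give
$$c\,r^{n-1}\le\mathcal H^{n-1}(\p^*\{w>0\}\cap B_r)\le C r^{n-1},\qquad r\le1/2,$$
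and every free boundary point is a limit of regular points.

Above the threshold we obtain the optimal size of the exceptional set.

\begin{thm}[Points of zero density]\label{T2}
Let $0<\gamma<1$, let $d$ be the least integer with $d\ge n_0(\gamma)$, and let $w$ be a minimizer in $B_1\subset\R^n$, $n\ge d$. The set of points of $F(w)$ at which $\{w=0\}$ has density zero has Hausdorff dimension at most $n-d$, and this bound is attained.

If $n=d$, each point of $F(w)$ is either an isolated point of $\{w=0\}$, or a point where $\{w=0\}$ has positive lower density.
\end{thm}

The codimension $d$ grows like $2/\gamma$ as $\gamma\to0$, whereas stability alone cannot give more than $7$. Both theorems rest on the next inequality, which to our knowledge is new also for $\gamma=0$.

\begin{thm}[Hardy inequality]\label{T3}
Let $-2<\gamma\le2/3$ and let $w$ be a minimizer in $\Omega$. Then
\be\label{hardy}
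\int|\nabla\psi|^2\,dx\ge\frac14\int\frac{\psi^2}{w^2}\,dx\qquad\text{for all }\psi\in C_c^\infty(\{w>0\}).
\ee
\end{thm}

The constant is optimal, as the half-space solution $w=x_n^+$ shows. For the same test functions the second variation gives \eqref{hardy} only with the constant $s(2-s)/4$. This is smaller than $1/4$ unless $\gamma=2/3$, and it is not even positive when $\gamma\le0$. The exponent $2/3$ appears as a special value also in \cite{KS,FR}. Here it marks the point where large perturbations take over from infinitesimal ones, which accounts for the two formulas in \eqref{n0}.

Finally we show that the blow-ups at points of zero density are not exhausted by the radial cones and their trivial extensions. This is in contrast with the rigidity found in \cite{SY2} as $\gamma\to1$ in a fixed dimension.

\begin{thm}[Non-radial cones]\label{T4}
For each $\gamma\in(0,1)$ and each integer $k\geq1$ there is $n_k(\gamma)$ such that in every dimension $n\ge n_k(\gamma)$ there are $k$ positive cones, no two of which differ by a rotation. If $\gamma\le1/2$ one can take $n_k(\gamma)=C(k)/\gamma$.
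\end{thm}

Our results concern the density of the contact set. Singular cones with a contact set of positive measure also exist \cite{SY1}, and we do not determine the first dimension in which they appear.

We prove Theorem \ref{T3} in Section 2, and in Section 3 we use it to find the dimensions in which positive cones exist. Section 4 contains the proofs of Theorems \ref{T1} and \ref{T2}. The cones of Theorem \ref{T4} are constructed in Section 5.

\section{The Hardy inequality}

The purpose of this section is to prove Theorem \ref{T3}. We compare $w$ with the functions $(w-t\varphi)^+$, which open a new patch of the contact set once $t$ is large, and we integrate the resulting inequalities in $t$ against a suitable power. No regularity of the free boundary is needed.

Throughout, $t_+^s$ means $t^s$ for $t>0$ and $0$ for $t\le0$, also when $s\le0$. We set
$$M(\zeta):=1-(1+s\zeta)(1-\zeta)_+^s,\qquad \zeta\ge0 .$$

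\begin{lem}\label{id}
Let $s>-1$, let $w$ solve \eqref{eq} in $\{w>0\}$, and let $0\le\varphi\in C_c^1(\{w>0\})$. Assume that $(w-\varphi)_+^s$ is integrable on the support of $\varphi$. Then $v:=(w-\varphi)^+$ satisfies
$$E(v)-E(w)=\int (w-\varphi)_+^s|\nabla\varphi|^2\,dx-\frac1{1+s}\int(1-|\nabla w|^2)\,w^s\,M\Big(\frac\varphi w\Big)\,dx .$$
\end{lem}

\begin{proof}
In $\{v>0\}$ we have $|\nabla v|^2=|\nabla\varphi|^2+2\nabla v\cdot\nabla w-|\nabla w|^2$. Hence $E(v)-E(w)$ equals
$$\int v_+^s|\nabla\varphi|^2+\frac2{1+s}\nabla(v^{1+s}-w^{1+s})\cdot\nabla w+(v_+^s-w^s)(1-|\nabla w|^2)\,dx .$$
The function $v^{1+s}-w^{1+s}$ is in $W^{1,1}$ and has compact support in $\{w>0\}$. We integrate the middle term by parts and use \eqref{eq}. With $\zeta=\varphi/w$, the last two terms become $(1-|\nabla w|^2)w^s$ times
$$\frac s{1+s}\big(1-(1-\zeta)_+^{1+s}\big)+(1-\zeta)_+^s-1=-\frac{M(\zeta)}{1+s}.\qedhere$$
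\end{proof}

\begin{lem}\label{beta}
If $|s|<1$ then
$$\int_0^\infty\zeta^{-s-2}M(\zeta)\,d\zeta=\int_0^1\zeta^{-s}(1-\zeta)^s\,d\zeta=:B\in(0,\infty),$$
and the first integral converges absolutely.
\end{lem}

\begin{proof}
Absolute convergence holds because $M=O(\zeta^2)$ near $0$, $M$ is integrable near $1$, and $M=1$ on $(1,\infty)$. The function
$$\Phi(\zeta):=\zeta^{-s-1}\,\frac{(1-\zeta)_+^{1+s}-1}{1+s}+\zeta^{-s}(1-\zeta)_+^{1+s}$$
is locally absolutely continuous on $(0,\infty)$, and
$$\Phi'=\zeta^{-s-2}M(\zeta)-\zeta^{-s}(1-\zeta)_+^s .$$
Since $\Phi=O(\zeta^{1-s})$ at $0$ and $\Phi\to0$ at infinity, the two integrals agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The second variation of $J$ in the direction $\psi$ gives
\be\label{stab}
\int|\nabla\psi|^2\ge\gamma(1-\gamma)\int u^{\gamma-2}\psi^2=\frac{s(2-s)}4\int\frac{\psi^2}{w^2},
\ee
which settles the case $s=1$. Assume now that $|s|<1$, and set
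$$f:=\frac{|\psi|}{\sqrt w},\qquad\varphi:=f^{\frac2{1+s}} .$$
As $2/(1+s)>1$, we have $\varphi\in C^1_c(\{w>0\})$, and $\nabla\varphi=0$ where $\varphi=0$. Since $s>-1$ and $w$ is bounded below on the support of $\varphi$, Fubini's theorem shows that $(w-t\varphi)_+^s$ is integrable there for almost every $t>0$. For these $t$ the function $(w-t\varphi)^+$ is a competitor of finite energy, and Lemma \ref{id} gives
$$t^2\int(w-t\varphi)_+^s|\nabla\varphi|^2\,dx\ge\frac1{1+s}\int(1-|\nabla w|^2)\,w^sM\Big(\frac{t\varphi}w\Big)\,dx .$$
We multiply by $t^{-s-2}$ and integrate over $t\in(0,\infty)$. At a point where $\varphi>0$, the substitution $\zeta=t\varphi/w$ and Lemma \ref{beta} yield
$$\int_0^\infty t^{-s}(w-t\varphi)_+^s\,dt=B\,w\,\varphi^{s-1},\qquad\int_0^\infty t^{-s-2}w^sM\Big(\frac{t\varphi}w\Big)dt=B\,\frac{\varphi^{1+s}}w .$$
The order of integration can be exchanged by the absolute convergence in Lemma \ref{beta}. Since $\varphi^{1+s}=f^2$ and $\varphi^{s-1}|\nabla\varphi|^2=4(1+s)^{-2}|\nabla f|^2$, we find
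\be\label{weighted}
\int w|\nabla f|^2\,dx\ge\frac{1+s}4\int(1-|\nabla w|^2)\frac{f^2}w\,dx .
\ee
On the other hand, $|\psi|=\sqrt w f$, so an integration by parts and \eqref{eq} give
\begin{align*}
\int|\nabla\psi|^2&=\int w|\nabla f|^2-\frac12f^2\Delta w+|\nabla w|^2\frac{f^2}{4w}\\
&=\int w|\nabla f|^2+\Big(|\nabla w|^2-s(1-|\nabla w|^2)\Big)\frac{f^2}{4w}.
\end{align*}
When we insert \eqref{weighted} all the terms in $|\nabla w|^2$ cancel, and what remains is $\int f^2/(4w)=\int\psi^2/(4w^2)$.
\end{proof}

\section{Positive cones}

From now on $0<\gamma<1$, that is $0<s<2$. In this section we show that positive cones exist exactly when $n\ge n_0(\gamma)$. By Theorem \ref{T3} and \eqref{stab}, every minimizer satisfies
\be\label{hk}
\int|\nabla\psi|^2\ge\kappa\int\frac{\psi^2}{w^2},\qquad\kappa:=\begin{cases}1/4&\text{if }s\le1,\\ s(2-s)/4&\text{if }s\ge1,\end{cases}
\ee
for $\psi\in C_c^\infty(\{w>0\})$. We notice that for $n\ge2$
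\be\label{equiv}
\frac\kappa{c_n^2}\le\frac{(n-2)^2}4\quad\Longleftrightarrow\quad n\ge n_0(\gamma).
\ee
Indeed, by \eqref{rad} the left inequality reads $(n-1)(n-3)\ge2(n-1)/s$ if $s\le1$. If $s\ge1$ it reads $(n-4+s)^2\ge4(2-s)$, and the smaller root $4-s-2\sqrt{2-s}$ is less than $2$.

\begin{prop}\label{pos}
If there is a positive cone in $\R^n$, then $n\ge n_0(\gamma)$.
\end{prop}

The averaging over the sphere in the proof is the one used with the stability inequality in \cite{FR}; see also \cite{M} for the equation $\Delta u=1/u$.

\begin{proof}
First let $n=1$. Then $u=a_\pm|x|^\beta$ on the two half-lines with $a_\pm>0$, and $u''=\gamma u^{\gamma-1}$ holds weakly on $\R$. Let $0\le\eta\in C_c^\infty(\R)$ with $\eta(0)=1$. For $\delta>0$,
$$0\le\frac{J(u+\delta\eta)-J(u)}{\delta^2}=\int\frac{\eta'^2}2+\frac{(u+\delta\eta)^\gamma-u^\gamma-\gamma u^{\gamma-1}\delta\eta}{\delta^2}\,dx .$$
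The last fraction is nonpositive by concavity, and it tends to $-\frac12\gamma(1-\gamma)u^{\gamma-2}\eta^2$ as $\delta\to0$. Since $u^{\gamma-2}\sim|x|^{-2}$ is not integrable, Fatou's lemma gives a contradiction.

Now let $n\ge2$ and write $w=|x|g$, with $g>0$ smooth on $\mathbb S^{n-1}$. Equation \eqref{eq} becomes
$$\Delta_{\mathbb S}g+(n-1)g=\frac s2\,\frac{1-g^2-|\nabla g|^2}g .$$
We divide by $g$ and take the average $\langle\cdot\rangle$ over the sphere:
$$\langle g^{-2}\rangle=c_n^{-2}+\Big(1+\frac2s\Big)\langle|\nabla\log g|^2\rangle\ge c_n^{-2}.$$
For radial $\psi\in C_c^\infty(\R^n\setminus\{0\})$, inequality \eqref{hk} states that
$$\int_0^\infty\psi'^2r^{n-1}dr\ge\kappa\,\langle g^{-2}\rangle\int_0^\infty\psi^2r^{n-3}dr .$$
The best constant in this one-dimensional inequality is $(n-2)^2/4$, and we conclude by \eqref{equiv}.
\end{proof}

The converse is contained in \cite{CT}, where it is proved by a one-dimensional calibration. We include a short argument of the same type.

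\begin{prop}[Carducci-Tortone]\label{radmin}
If $n\ge n_0(\gamma)$, then $w=c_n|x|$ is a minimizer in $\R^n$.
\end{prop}

\begin{proof}
Since $E(\max\{v,w\})+E(\min\{v,w\})=E(v)+E(w)$, it suffices to consider competitors which lie on one side of $w$.

For a competitor $u+h$ with $h\ge0$ we use the equation for $u$, and the fact that $t^\gamma$ has positive third derivative:
$$J(u+h)-J(u)\ge\frac12\int|\nabla h|^2-\frac{s(2-s)}{4c_n^2}\frac{h^2}{|x|^2}\,dx .$$
This is nonnegative by \eqref{equiv} and the classical Hardy inequality.

Next let $v=\chi w$, with $0\le\chi\le1$ and $\chi=1$ outside a ball. Set
$$\tau:=\log|x|,\qquad N:=n+s,\qquad\sigma:=\min\{s,1\},\qquad k:=\frac N{1+\sigma},$$
and denote $\p_\tau$ by a prime. We have $|\nabla v|^2\ge c_n^2(\chi+\chi')^2$ and $c_n^{-2}=(2N-s-2)/s$. After integrating the term $2\chi^{1+s}\chi'$ by parts we obtain
$$E(v)-E(w)\ge c_n^{2+s}\int_{\mathbb S^{n-1}}\int_\R e^{N\tau}\Big(\chi^s\chi'^2-(2N-s-2)\Lambda(\chi)\Big)d\tau\,d\theta,$$
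where $\Lambda(\chi):=\int_\chi^1t^{s-1}(1-t^2)\,dt$. From $\chi'^2\ge2k(1-\chi)\chi'-k^2(1-\chi)^2$ and another integration by parts,
$$\int_\R e^{N\tau}\chi^s\chi'^2\,d\tau\ge\int_\R e^{N\tau}G(\chi)\,d\tau,\qquad G(\chi):=2kN\int_\chi^1t^s(1-t)\,dt-k^2\chi^s(1-\chi)^2 .$$
Now $G(1)=\Lambda(1)=0$, and
$$-G'(\chi)=k^2\chi^{s-1}(1-\chi)\big(2\sigma\chi+s(1-\chi)\big)\ge-\sigma k^2\Lambda'(\chi).$$
Hence $G\ge\sigma k^2\Lambda$, and it remains to check that $\sigma k^2\ge2N-s-2$. The difference of the two sides equals
$$\frac s{(1+s)^2}(n-1)\Big(n-3-\frac2s\Big)\quad\text{if }s\le1,\qquad\frac{(n-4+s)^2}4-(2-s)\quad\text{if }s\ge1,$$
and it is nonnegative for $n\ge n_0(\gamma)$.
\end{proof}

\section{Measure theoretic properties of the contact set}

Here we deduce Theorems \ref{T1} and \ref{T2} by a blow-up argument. We use the following standard facts.

\begin{enumerate}
\item[(a)] Minimizers in $B_1$ with $0\in F(w)$ are Lipschitz in $B_{1/2}$ with a universal bound, and locally uniform limits of minimizers are minimizers \cite{P1,AP}.
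\item[(b)] If $x_0\in F(w)$, the rescalings $w(x_0+rx)/r$ are precompact as $r\to0$, and each limit (blow-up) is a cone. A blow-up of a cone at a free boundary point $x_0\ne0$ is constant in the direction $x_0$. A cone which is constant in one direction restricts to a cone in the orthogonal hyperplane. These are consequences of Weiss's monotonicity formula \cite{We} and of (a).
\item[(c)] The set of points of $F(w)$ at which no blow-up is invariant under a $(j+1)$-dimensional space of translations has Hausdorff dimension at most $j$. This is Almgren's stratification theorem, see \cite{Wh}, applied to the Weiss density.
\end{enumerate}

\begin{lem}\label{conv}
Let $w_k$ be minimizers which converge locally uniformly to $w$. If $0\in F(w_k)$ for all $k$, then $0\in F(w)$. If $w=0$ in $B_{3\rho}(x_0)$, then $w_k=0$ in $B_\rho(x_0)$ for all large $k$.
\end{lem}

\begin{proof}
By \eqref{eq}, $\Delta w_k^2=s+(2-s)|\nabla w_k|^2\ge s$ in $\{w_k>0\}$. If $w_k(y)>0$, the maximum principle applied to $w_k^2-\frac s{2n}|x-y|^2$ gives
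$$\max_{\overline B_\rho(y)}w_k^2\ge\frac s{2n}\rho^2 .$$
By continuity the same holds for $y\in F(w_k)$. Both claims follow.
\end{proof}

In particular, if the contact sets of the $w_k$ have empty interior then so does the contact set of $w$.

\begin{prop}\label{thin}
If there is a thin cone in $\R^n$, then $n\ge n_0(\gamma)$. If moreover $n<n_0(\gamma)+1$, every thin cone is positive.
\end{prop}

\begin{proof}
Suppose that a thin cone in $\R^n$ vanishes at some $x_0\ne0$. Then $n\ge2$ and $x_0$ is a free boundary point. A blow-up at $x_0$ is thin by Lemma \ref{conv}, so by (b) we obtain a thin cone in $\R^{n-1}$. We repeat this until we reach a positive cone in some $\R^j$, with $1\le j\le n-1$. Proposition \ref{pos} gives $j\ge n_0(\gamma)$, hence $n\ge n_0(\gamma)+1$. If there is no such $x_0$ the cone is positive, and Proposition \ref{pos} applies directly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
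The second statement is Proposition \ref{radmin}. For the first one, by scaling it is enough to find a ball of universal radius in $\{w=0\}\cap B_{1/2}$.

If this is not possible, there are minimizers $w_k$ in $B_1$ with $0\in F(w_k)$ such that $\{w_k=0\}\cap B_{1/2}$ contains no ball of radius $1/k$. By (a) a subsequence converges to a minimizer $w$ in $B_{1/2}$. By Lemma \ref{conv}, $0\in F(w)$ and $\{w=0\}$ has empty interior. A blow-up of $w$ at $0$ is then a thin cone, and Proposition \ref{thin} contradicts $n<n_0(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $x_0\in F(w)$ be a point of density zero for $\{w=0\}$. By Lemma \ref{conv} every blow-up at $x_0$ is thin. If such a blow-up is invariant under a $j$-dimensional space of translations, it restricts to a thin cone in $\R^{n-j}$, and Proposition \ref{thin} gives $j\le n-d$. The dimension bound follows from (c). It is attained by the radial cone of $\R^d$ extended trivially to $\R^n$, which is a minimizer by Proposition \ref{radmin} and Fubini's theorem.

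Now let $n=d$, and assume that $\{w=0\}$ has lower density zero at $x_0\in F(w)$. The set $\mathcal B$ of all blow-ups at $x_0$ is connected in the locally uniform topology, since it is the limit set of a continuous precompact path. By Lemma \ref{conv}, $\mathcal B$ contains a thin cone, and the thin cones form a closed subset of $\mathcal B$. By Proposition \ref{thin} they are exactly the positive cones in $\mathcal B$, which form an open subset. Thus all blow-ups are positive.

If $w$ had zeros $x_k\to x_0$ with $x_k\neq x_0$, a blow-up along the radii $|x_k-x_0|$ would vanish somewhere on the unit sphere. Hence $x_0$ is an isolated zero.
\end{proof}

\section{Non-radial cones}

This last section is devoted to Theorem \ref{T4}. The proof of Proposition \ref{pos} shows that a positive cone cannot be much smaller than $|x|/n$ on average. We start with a converse.

\begin{lem}\label{suff}
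Let $n\ge3$, and let $w$ be a solution of \eqref{eq} in $\R^n\setminus\{0\}$ which is homogeneous of degree one and satisfies $w\ge\frac2{n-2}|x|$. Then $w$ is a minimizer.
\end{lem}

\begin{proof}
The inequality between arithmetic and geometric means gives $t^\gamma+(1-\gamma)t^2\ge(2-\gamma)t$ for $t\ge0$, that is
$$t^\gamma-1-\gamma(t-1)\ge-(1-\gamma)(t-1)^2 .$$
The function $u$ solves $\Delta u=\gamma u^{\gamma-1}$ weakly in $\R^n$, and $2(1-\gamma)u^{\gamma-2}=\beta(2-\beta)w^{-2}\le w^{-2}$. Thus for any competitor $u+h\ge0$,
$$J(u+h)-J(u)\ge\frac12\int|\nabla h|^2-\frac{h^2}{w^2}\,dx\ge0$$
by the classical Hardy inequality.
\end{proof}

We will construct many solutions with $w\ge c|x|/\sqrt n$. They oscillate around the trivial extension of the radial solution of $\R^2$. The shooting argument is of the kind used by Hsiang \cite{H} for minimal hypersurfaces in spheres.

Write $x=(z,y)\in\R^2\times\R^m$ with $m=n-2$, and set $\eps:=1/m$. We look for solutions of the form
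\be\label{ans}
w=\sqrt{\gamma/2}\;|z|\,Y(\tau)^{1/\beta},\qquad e^\tau=\sqrt m\,\frac{|z|}{|y|}.
\ee
Then $u$ is a multiple of $|z|^\beta Y$, and $\Delta u=\gamma u^{\gamma-1}$ becomes
\be\label{ode}
(1+\eps e^{2\tau})Y''+\big(2\beta-(1-2\eps)e^{2\tau}\big)Y'+\omega(Y)(Y-1)=0,
\ee
where
$$\omega(Y):=\beta^2\,\frac{Y-Y^{\gamma-1}}{Y-1},\qquad\omega(1)=2\beta .$$
Equation \eqref{ode} makes sense also for $\eps=0$ and for $\gamma=0$, and we allow these values where indicated. We match at $\tau=3$ the solutions which are regular on $\{y=0\}$ with those which are regular on $\{z=0\}$.

\subsection{The outer solutions.}
In the variable $e^{-\tau}$, equation \eqref{ode} has the usual regular singular point of a radial equation in $\R^m$. For each $b>0$ there is a unique local solution which is a smooth even function of $e^{-\tau}$ with $Y(+\infty)=1+b$, and it depends continuously on $b$.

\begin{lem}\label{outer}
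For $0<\eps\le1$ this solution exists on $[3,\infty)$, and there
$$1+\frac b2\le Y\le1+b,\qquad0<Y'<8e^{-2\tau}(Y-1).$$
\end{lem}

\begin{proof}
For $Y>1$ we have $1\le\omega\le4$. Set $q:=e^{-2\tau}$ and $P:=Y'/(q(Y-1))$. By \eqref{ode},
$$(q+\eps)P'=(1-sq)P-\omega-(q+\eps)\,q\,P^2,$$
and the expansion of $Y$ at infinity gives $P\to\omega(1+b)\in[1,4]$. For $\tau\ge3$ the right hand side is negative at $P=0$ and positive at $P=8$. Therefore $P$ stays in $(0,8)$ as $\tau$ decreases from $+\infty$ to $3$. Since $(\log(Y-1))'=qP$, the function $\log(Y-1)$ varies by at most $4e^{-6}$ on this interval.
\end{proof}

Thus $b\mapsto(Y(3)-1,Y'(3))$ is a continuous curve $\Gamma$ in the open first quadrant which joins the origin to infinity.

\subsection{The inner solutions.}
Let $\xi=e^\tau$ and $f(\xi)=\xi^\beta Y$. Then \eqref{ode} is equivalent to
\be\label{odef}
(1+\eps\xi^2)f''+\frac{f'}\xi-\big(1+(2\beta-3)\eps\big)\xi f'+\beta\big(1+(\beta-2)\eps\big)f=\beta^2f^{\gamma-1}.
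\ee
For each $A>0$ there is a unique smooth even local solution with $f(0)=A$. It depends continuously on $(A,\eps,\gamma)$ on each compact interval on which it exists and is positive. The corresponding point $(Y-1,Y')$ is never the origin, which is an equilibrium of \eqref{ode}. We let $\theta(\tau)$ be its polar angle, normalized by $\theta(-\infty)=-\arctan\beta$.

\begin{lem}\label{inner}
Let $\eps=0$ and $0\le\gamma<1$. For all small $A$ the solution exists and is positive for $\tau\le3$, and $\theta(3)\to-\infty$ as $A\to0$.
\end{lem}

\begin{proof}
As $A\to0$, the functions $A^{-1}f(A^{1/\beta}\xi)$ converge locally in $C^1$ to the solution of
$$f_0''+\frac{f_0'}\xi=\beta^2f_0^{\gamma-1},\qquad f_0(0)=1 .$$
This solution is increasing and global. Hence $\xi f_0'\ge\frac12\beta^2\xi^2f_0^{\gamma-1}$, which gives $f_0\ge c\,\xi^\beta$. The function $Y_0=\xi^{-\beta}f_0\ge c$ solves
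$$Y_0''+2\beta Y_0'+V'(Y_0)=0,\qquad V'(Y):=\beta^2(Y-Y^{\gamma-1}).$$
The potential $V$ is strictly convex and tends to $+\infty$ at infinity, and its only critical point is $1$. Since the energy $\frac12Y_0'^2+V(Y_0)$ decreases at the rate $2\beta Y_0'^2$, we find $(Y_0,Y_0')\to(1,0)$ as $\tau\to\infty$.

Consequently, given $\delta>0$ there is $L$ such that for all small $A$ the point $(Y,Y')$ is within $\delta$ of $(1,0)$ at the time $\tau_A:=L+\beta^{-1}\log A$. On $[\tau_A,0]$ the coefficient $a:=2\beta-e^{2\tau}$ of $Y'$ in \eqref{ode} lies in $[1,2\beta]$, so $\frac12Y'^2+V(Y)$ does not increase. Thus $(Y,Y')$ stays within $C\delta$ of $(1,0)$ on $[\tau_A,0]$, and by Gronwall's inequality also on $[0,3]$.

The angle satisfies
$$\theta'=-\big(\sin^2\theta+a\sin\theta\cos\theta+\omega\cos^2\theta\big).$$
As $\beta<2$, for $\delta$ small we have $a^2\le4\beta^2\le4\omega-c$ on $[\tau_A,0]$. Hence $\theta'\le-c'<0$ on this interval, whose length tends to infinity as $A\to0$. On the two remaining intervals $\theta$ can increase by at most $\pi$ on each, because $\theta'=-1$ whenever $\cos\theta=0$.
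\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Fix $\gamma_0\in[0,1)$. By Lemma \ref{inner} there are compact intervals $I\subset(0,1)$, arbitrarily close to $0$, such that for $(\eps,\gamma)=(0,\gamma_0)$ the angle $\theta(3)$ varies by more than $3\pi$ as $A$ ranges over $I$. By continuous dependence the same is true for $(\eps,\gamma)$ near $(0,\gamma_0)$. Moreover there is $\delta(I)\in(0,1)$ such that for these parameters
$$f^{1/\beta}\ge2\delta(I)\quad\text{on }[0,e^3],\qquad\text{for all }A\in I .$$

Let $m$ be large and let $\gamma>0$ be close to $\gamma_0$. As $A$ ranges over $I$, some portion of the path $(Y(3)-1,Y'(3))$ crosses the closed first quadrant from one half-axis to the other and avoids the origin. It must meet the curve $\Gamma$. At an intersection point the inner and outer solutions fit together, and \eqref{ans} defines a positive smooth solution $w$ of \eqref{eq} in $\R^n\setminus\{0\}$, homogeneous of degree one.

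We estimate
$$\mu(w):=\sqrt{2m/\gamma}\;\min_{|x|=1}w .$$
In the region $\tau\le3$ we have $\sqrt{2m/\gamma}\,w=|y|f^{1/\beta}$, and $|y|\ge|x|/2$ for $m$ large. In the region $\tau\ge3$ we have $Y>1$ and $|x|\le\sqrt m\,|z|$. Evaluating also at $z=0$, and using $\beta<2$ and $A<1$, we obtain
$$\delta(I)\le\mu(w)\le A^{1/\beta}\le\sqrt A .$$

Now choose intervals $I_1,\dots,I_k$ as above, with $I_{j+1}\subset(0,\delta(I_j)^2)$. For $(\eps,\gamma)$ close to $(0,\gamma_0)$ they give solutions $w_1,\dots,w_k$ with
$$\mu(w_1)>\dots>\mu(w_k)\ge\delta(I_k).$$
In particular no two of them differ by a rotation. If in addition
$$m\ge\frac8{\gamma\,\delta(I_k)^2},$$
then $w_j\ge\frac2m|x|=\frac2{n-2}|x|$, and by Lemma \ref{suff} each $w_j$ is a minimizer.

Taking $\gamma_0=\gamma$ proves the first statement. For the second one we cover $[0,1/2]$ by finitely many of the neighborhoods of the points $\gamma_0$ found above.
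\end{proof}

\end{document}
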